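\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1.0in]{geometry}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\al{\alpha}
\def\ep{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\fp}{fp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title[Turbulent core dynamics for vortex filaments]{Turbulent Core Dynamics for Vortex Filaments of Arbitrary Shape and the Binormal Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct global weak solutions to the 3D Euler equations whose initial vorticity is concentrated on an arbitrary smooth simple closed curve. They satisfy the local energy inequality and are irrotational outside a tube of radius $\sqrt{\nu t}$ around an evolving central curve. We also prove that every smooth embedded closed solution of the binormal flow is a limit of dissipative, and of energy-conserving, weak solutions with vorticity confined to tubes of radius $\ep$. This is the existence form of the vortex filament conjecture in the class of weak solutions, with no symmetry assumption. The proof combines the $h$-principle with a representation of the pressure in terms of the motion of the curve, and with a Nash--Moser argument for the resulting nonlocal filament equation.
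\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

We study vortex filaments, that is, flows of an ideal fluid whose vorticity is concentrated near a closed curve. Since the work of Da Rios \cite{DaRios}, such a curve is expected to move along its binormal at a speed proportional to its curvature.

Two questions arise. Can the Euler equations be solved, with decreasing energy, when the initial vorticity is carried by a curve? Is a given solution of Da Rios' law the limit of Euler flows with thinner and thinner cores? To our knowledge, the first has been answered only for circles, and the second only under axial or helical symmetry. In this work we answer both for curves of arbitrary shape, in the class of weak solutions obeying the local energy inequality.

\subsection{Euler equations}
The velocity $v$, the pressure $p$ and the energy dissipation $\mathcal D$ are related on $(0,T)\times\R^3$ by
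\begin{align}
\partial_tv+\dv(v\otimes v)+\nabla p&=0,\tag{Ea}\label{Ea}\\
\dv v&=0,\tag{Eb}\label{Eb}\\
\partial_t\tfrac12|v|^2+\dv\bigl((\tfrac12|v|^2+p)v\bigr)&=-\mathcal D.\tag{Ec}\label{Ec}
\end{align}
A \emph{solution} is a locally bounded pair $(v,p)$ satisfying \eqref{Ea}--\eqref{Eb} in distributions, with $v$ taken weakly continuous in time. It is \emph{dissipative} if $\mathcal D\ge0$, as in \cite{DR00}, and \emph{conservative} if $\mathcal D=0$. It has \emph{initial datum} $v^\circ$ if $|v|^2$ and $p$ are locally integrable up to $t=0$ and $v(t)\to v^\circ$ in $L^1_{\rm loc}$. For all solutions below, the energy $\frac12\int|v|^2dx$ agrees for almost every $t$ with a continuous function, which we denote by $E(t)$.

\subsection{Filaments and the binormal flow}
A \emph{filament} is a smooth embedding $z$ of $\T=\R/\mathbb Z$ in $\R^3$. We write $z'=\partial_\al z$. After rescaling time, we may assume unit circulation. The vorticity is then the measure $z'\delta_z$, defined by $\varphi\mapsto\int_\T\varphi(z)\cdot z'\,d\al$, and the velocity is
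\begin{equation}\label{BS}
u[z](x)=\frac1{4\pi}\int_\T\frac{z'(\al)\times(x-z(\al))}{|x-z(\al)|^3}\,d\al .
\end{equation}
This field grows like $1/\dist(x,z)$ near the curve, so its energy is infinite. If the vorticity is spread over a core of radius $a$, formal asymptotics give the law
\begin{equation}\tag{F}\label{F}
\Bigl(\partial_tz-\frac1{4\pi}\bigl(\ell(a)B[z]+Q[z]\bigr)\Bigr)\times z'=0,
\qquad B[z]=\frac{z'\times z''}{|z'|^3},\qquad \ell(a)=\log\frac1a+c_0,
\end{equation}
see \cite{MS72,CT78}. Here $B$ is the curvature times the binormal, $Q$ is the finite part of the Biot--Savart integral, defined in \eqref{defQ}, and $c_0$ depends on the profile of the core. In the slow time $\tau=t|\log a|/4\pi$, the leading part of \eqref{F} is the \emph{binormal flow}
\begin{equation}\tag{BF}\label{BF}
\partial_\tau\gamma=B[\gamma].
\end{equation}
It preserves $|\gamma'|$. Every smooth regular closed curve is the datum of a unique smooth solution of \eqref{BF}, at least for a short time, since the unit tangent solves the Schr\"odinger map equation (see \cite{JSm12} and the references therein).

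\subsection{Background}
The \emph{vortex filament conjecture} asks for Euler flows whose vorticity remains concentrated near a given solution of \eqref{BF}; see \cite{JS17,DDMW22}. It holds for circles \cite{Fra70,BCM00} and helices \cite{DDMW22,DLM}, where the symmetry makes the problem two-dimensional. For general curves, Jerrard and Seis \cite{JS17} proved a conditional result for energy-conserving weak solutions: if the vorticity stays within $O(\ep)$ of a curve in the flat norm, and the energy is nearly minimal, then the curve follows \eqref{BF}. Their result does not provide such solutions.

For the Navier--Stokes equations, the Cauchy problem with filament data was solved in \cite{BGH23}. The binormal motion was justified for rings at high Reynolds number in \cite{GS24}, and for general curves at low Reynolds number and short times in \cite{FV}.

For the Euler equations, convex integration \cite{DS09,DS10} yields solutions that are turbulent only in a growing zone around an initial singularity. This was carried out for planar vortex sheets in \cite{Sz11,MS23}. The local energy inequality was incorporated for flat sheets and flat Rayleigh--Taylor interfaces in \cite{GK22,GK25}. The closest result to ours is that of Gancedo, Hidalgo-Torn\'e and Mengual \cite{GHM25}. Starting from a \emph{circular} filament, they construct local-in-time weak solutions with finite and decreasing total energy, whose vorticity lies in a thickening ring. The existence results for general finite-energy data on the torus \cite{Wie11,GE26} do not apply to \eqref{BS} and do not localize the vorticity.

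\subsection{Main results}
Our method follows the same general program as the work of Luna-Velasco and Mengual \cite{LM26} on the Muskat problem with viscosity jump. They avoid solving for the vorticity inside the mixing zone by writing the pressure as a layer potential, whose densities are read off from the motion of the boundary. That motion is then chosen so that the remaining interior fields satisfy the hull condition. In codimension two, the Bernoulli function $p+\frac12|v|^2$ plays a role similar to that of their harmonic pressure.

Given filaments $z(t)$ and radii $a(t)>0$, we say that $v$ \emph{has core $(z,a)$} if the curves are uniformly chord--arc and, for every $t$ and some constant $C$,
\begin{equation}\label{core}
v(t)=u[z(t)]\quad\text{on }\{\dist(\cdot,z(t))\ge a(t)\},\qquad \|v(t)\|_{L^\infty}\le\frac C{a(t)}.
\end{equation}
The vorticity is then supported in the tube of radius $a$. Moreover, for $a\le1$,
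\begin{equation}\label{Lq}
\|v(t)-u[z(t)]\|_{L^q}\le C_q\,a(t)^{2/q-1},\qquad1\le q<2.
\end{equation}
For $q=1$, this says that $\curl v$ is within $O(a)$ of $z'\delta_z$ in the flat norm.

\begin{theorem}\label{thm1}
Let $z^\circ$ be a filament and let $\nu>0$. There exist filaments $z(t)$, $t\ge0$, and infinitely many dissipative solutions on $(0,\infty)\times\R^3$ with initial datum $u[z^\circ]$ and core $(z,\sqrt{\nu t})$. Their energy is finite and strictly decreasing on $(0,\infty)$. For small $t$,
\[
z(t)=z^\circ+\frac{t|\log t|}{8\pi}B[z^\circ]+O(t),\qquad E'(t)=-\frac{L(t)}{8\pi t},
\]
where $L(t)$ is the length of $z(t)$.
\end{theorem}

\begin{theorem}\label{thm2}
Let $\gamma$ be a smooth solution of \eqref{BF} on $[0,S]$ consisting of filaments of length $L$. Set $T_\ep=4\pi S/|\log\ep|$ and choose either
\[
{\rm(i)}\quad a(t)=\ep\sqrt{t/T_\ep},\qquad\text{or}\qquad{\rm(ii)}\quad a(t)=\ep .
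\]
For all small $\ep>0$ there exist filaments $z^\ep(t)$ and infinitely many solutions $v^\ep$ on $(0,T_\ep)\times\R^3$ with core $(z^\ep,a)$, with constants independent of $\ep$, such that
\begin{equation}\label{limit}
\sup_{0\le\tau\le S}\Bigl\|z^\ep\Bigl(\frac{4\pi\tau}{|\log\ep|}\Bigr)-\gamma(\tau)\Bigr\|_{C^n}\le\frac{C_n}{|\log\ep|}\qquad\text{for every }n.
\end{equation}
In case {\rm(i)} they are dissipative and have initial datum $u[\gamma(0)]$. In case {\rm(ii)} they are conservative, with constant energy $E=\frac L{4\pi}|\log\ep|+O(1)$.
\end{theorem}

By \eqref{Lq} and \eqref{limit}, in both cases
\[
\curl v^\ep\Bigl(\frac{4\pi\tau}{|\log\ep|}\Bigr)\longrightarrow\gamma'(\tau)\,\delta_{\gamma(\tau)}\qquad\text{in distributions, for }0<\tau<S.
\]
In case (i) the whole family has the same initial datum. Case (ii) provides flows with the type of concentration and the energy considered in \cite{JS17}; no initial datum is prescribed there.

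Inside the core our velocities are only bounded, and their vorticity is a distribution. We make no claim about the conjecture for smooth solutions, nor about all weak solutions with a given datum.

\subsection{Organization of the paper}
\begin{description}
\item[Section~\ref{s2}] Defines subsolutions and states the $h$-principle.
\item[Section~\ref{s3}] Gives the pressure formulation and explains the strategy.
\item[Section~\ref{s4}] Builds a subsolution around a moving curve, under two compatibility conditions.
\item[Section~\ref{s5}] Shows that \eqref{F} implies these conditions.
\item[Section~\ref{s6}] Solves \eqref{F} near a solution of \eqref{BF}.
\item[Section~\ref{s7}] Proves the two theorems.
\item[Section~\ref{s8}] Contains the linear estimates needed in Section~\ref{s6}.
\item[Appendix~\ref{sA}] Proves the $h$-principle.
\end{description}

\subsection{Notation}
\begin{itemize}
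\item We write $z_h=z(\al+h)$ and $\Delta_hz=z_h-z(\al)$. A family of curves is \emph{uniformly chord--arc} if $C^{-1}|h|\le|\Delta_hz|\le C|h|$ for $|h|\le\frac12$. In that case
\begin{equation}\label{ahl}
|\{\al:|x-z(\al)|<r\}|\le Cr\qquad\text{for all }x\in\R^3,\ r>0.
\end{equation}
\item For a kernel $\psi$ on $\R^3$ and a density $\mathsf g$ on $\T$, we set
\[
\psi_a=a^{-3}\psi(\cdot/a),\qquad y=x-z(\al),\qquad\psi_a[\mathsf g](x)=\int_\T\psi_a(y)\,\mathsf g(\al)\,d\al .
\]
\item The \emph{force} of a vector field $f$ is $\int f\,dx$. Its \emph{torque} about $x_0$ is $\int(x-x_0)\times f\,dx$.
\end{itemize}

\section{H-principle and dissipative solutions}\label{s2}
In this section we reduce the problem to the construction of an averaged flow. It carries a Reynolds stress $R$ and a turbulent energy flux $\Phi$.

\begin{definition}[Subsolution]\label{defsub}
Let $\Omega\subset(0,T)\times\R^3$ be open and nonempty. A \emph{subsolution} with turbulence zone $\Omega$ and dissipation $\mathcal D$ is a locally bounded tuple $(\bar v,p,R,\Phi)$, with $R$ symmetric, such that
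\begin{gather*}
\partial_t\bar v+\dv(\bar v\otimes\bar v+R)+\nabla p=0,\qquad\dv\bar v=0,\\
\partial_te+\dv\bigl((e+p)\bar v+R\bar v+\Phi\bigr)=-\mathcal D,\qquad e:=\tfrac12|\bar v|^2+\tfrac12\tr R,
\end{gather*}
in distributions. We require that $R$ and $\Phi$ vanish almost everywhere outside $\Omega$, that the tuple be continuous and $R$ positive definite in $\Omega$, and that
\[
\mathcal M:=|\bar v|+\sqrt{\tr R}+\frac{2|\Phi|}{\lambda_{\min}(R)}
\]
be bounded on the intersection of $\Omega$ with each compact subset of $(0,T)\times\R^3$.
\end{definition}

\begin{theorem}[$h$-principle]\label{hp}
Given a subsolution, there are infinitely many solutions $v$ of \eqref{Ea}--\eqref{Ec} with the same $p$ and $\mathcal D$, such that $v=\bar v$ almost everywhere outside $\Omega$ and $|v|\le2\mathcal M$ almost everywhere in $\Omega$. If $\Omega$ is bounded in space on bounded time intervals, then $\int(\frac12|v|^2-e)\,dx=0$ for almost every $t$.
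\end{theorem}

This is a variant of the results of Gebhard and Kolumb\'an \cite{GK22,GK25}. As we need the pointwise bound, we prove it in Appendix~\ref{sA}.

\section{Sketch of the proof}\label{s3}
We first derive the identity on which the construction rests. The other two subsections are only motivation.

\subsection{A pressure formulation for moving filaments}
Let $z(t)$ be any moving filament. For a test field $\varphi$, integration by parts in $\al$ gives
\[
\frac d{dt}\int_\T\varphi(z)\cdot z'\,d\al=\int_\T(\curl\varphi)(z)\cdot\sigma\,d\al,\qquad\sigma:=\partial_tz\times z'.
\]
Thus $\partial_t(z'\delta_z)=\curl(\sigma\delta_z)$. Applying $\curl(-\Delta)^{-1}$, we find that $u=u[z]$ satisfies
\begin{equation}\label{press}
\partial_tu+\nabla P=\sigma\delta_z,\qquad P(x)=\frac1{4\pi}\int_\T\frac{\sigma(\al)\cdot(x-z(\al))}{|x-z(\al)|^3}\,d\al .
\end{equation}
Away from the curve, $P$ is harmonic and $u$ solves the Euler equations with pressure $P-\frac12|u|^2$. This holds \emph{whatever the motion of the curve}. The density $\sigma$ is the counterpart of the Saffman--Taylor densities of \cite{LM26}, which are likewise explicit in the normal velocity of the boundary. Because of \eqref{press}, the error in the momentum equation is supported in the core from the outset, and the vorticity equation never has to be solved there.

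\subsection{The straight filament}
Consider a planar point vortex spreading into a radial vorticity $\bar\omega$ supported in a disc of radius $a(t)$. A symmetric stress supported in the disc has no torque. Hence $\int|x|^2\bar\omega\,dx$ keeps its initial value, which is zero. The profile must therefore have vanishing second moment (cf.\ \cite{GHM25}). The spreading releases energy at the rate $\dot a/(4\pi a)$ per unit length, and this will be the dissipation.

\subsection{Curved filaments}
The bound $|v|\lesssim1/a$ allows Reynolds stresses of size $a^{-2}$. The core then acts as a thin rod, which can transmit a force $O(1)$ but only a bending moment $O(a)$. We therefore need the Magnus force on the curve to be $O(a)$, with zero resultant and zero torque. The same type of force balance underlies the formal theory of \cite{MS72}.

The binormal flow leaves a force of size one. Any finite expansion in powers of $1/|\log a|$ leaves a force much larger than $a$. For this reason we solve \eqref{F} exactly. The operator $Q$ is more singular than $B$ by a logarithm of the frequency, so it is not a perturbation in a fixed Sobolev space. However, its linearization is skew-adjoint up to a term of logarithmic order, and this is enough for the Nash--Moser theorem.

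\section{The subsolution}\label{s4}
Let $z(t)$ be uniformly chord--arc filaments and let $a(t)>0$, for $0<t<T\le\infty$. We assume that $z:(0,T)\to C^\infty(\T;\R^3)$ and $a$ are continuous and piecewise $C^1$, with at most one exceptional time $t_1$, and that
\begin{equation}\label{speed}
|\partial_tz|+|\dot a|\le C/a .
\end{equation}
Constants in this section depend only on the chord--arc constant and on those in \eqref{speed}, \eqref{C1} and \eqref{C2}.

\subsection{The turbulence zone}
We take $\Omega=\{(t,x):\dist(x,z(t))<a(t),\ t\ne t_1\}$.

Fix a real radial $\psi\in C_c^\infty(B_{1/8})$, not identically zero, with $\int\psi=0$. Put $\zeta=\psi*\psi$, and define the smooth radial function $\eta$ by $x\eta=-\nabla\zeta$. Then $\hat\zeta\ge0$ and $\nabla\hat\eta(\xi)=-\xi\hat\zeta(\xi)$, so $\hat\eta$ is radially nonincreasing, $\hat\eta\ge0$ and $\hat\eta(0)>0$. We normalize $\psi$ so that $\hat\eta(0)=1$. Thus
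\begin{equation}\label{kernel}
\int\eta=1,\qquad\int x_ix_j\eta=\delta_{ij}\int\zeta=0,\qquad x\,\eta_a=-a^2\nabla\zeta_a .
\end{equation}
Fix also smooth functions $\beta,\chi\ge0$ of integral one, with $\beta$ compactly supported in $B_{1/4}$ and $\{\chi>0\}=B_1$. The function $\chi_a[1]$ is positive exactly in the open tube of radius $a$, and $\chi_a[1]\le Ca^{-2}$ by \eqref{ahl}.

\subsection{The velocity and the pressure}
We define
\[
\bar v=\eta_a*u[z],\qquad\bar P=\eta_a*P,\qquad\bar\omega=\curl\bar v=\eta_a[z'] .
\]
By the mean value property, $\bar v=u[z]$ and $\bar P=P$ outside the tube. At infinity, $\bar v=O(|x|^{-3})$ and $\bar P=O(|x|^{-2})$. By \eqref{ahl},
\begin{equation}\label{vbound}
|\nabla^j\bar v|\le C_j\int_\T\frac{d\al}{(a+|y|)^{2+j}}\le\frac{C_j}{a^{1+j}} .
\end{equation}
We have $\partial_t\eta_a=a\dot a\,\Delta\zeta_a$ and $\Delta u=-\curl(z'\delta_z)$. Hence \eqref{press} and \eqref{kernel} give
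\begin{equation}\label{mpress}
\partial_t\bar v+\nabla\bar P=\int_\T s_\al\,d\al,\qquad s_\al:=\eta_a(y)\,b_\al\times z',\qquad b_\al:=\partial_tz+\frac{\dot a}a\,y .
\end{equation}
Since $\dv(\bar v\otimes\bar v)=\bar\omega\times\bar v+\nabla\frac12|\bar v|^2$, it follows that
\begin{equation}\label{resid}
\partial_t\bar v+\dv(\bar v\otimes\bar v)+\nabla\bigl(\bar P-\tfrac12|\bar v|^2\bigr)=\int_\T f_\al\,d\al,\qquad f_\al:=\eta_a(y)\,(b_\al-\bar v)\times z' .
\end{equation}

We next compute the force and the torque of $f_\al$, and the power of $s_\al$. Set
\[
U=(\eta_a*\bar v)(z),\qquad\mathsf f=(\partial_tz-U)\times z',\qquad\mathsf M_0=-a^2(\zeta_a*\bar v)(z).
\]
Expanding the double cross product, and using \eqref{kernel} and $\dv\bar v=0$,
\begin{equation}\label{torque0}
\int\eta_a(y)\,y\times(\bar v\times z')\,dx=a^2\int\zeta_a(y)\,(z'\cdot\nabla)\bar v\,dx=-\mathsf M_0' .
\end{equation}
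The field $s_\al$ has no torque about $z(\al)$, because the first and second moments of $\eta$ vanish. Therefore
\begin{equation}\label{forces}
\int f_\al\,dx=\mathsf f,\qquad\int y\times f_\al\,dx=\mathsf M_0' .
\end{equation}
Finally, $\eta_a(y)\,y\times z'=-a^2\curl(\zeta_a(y)z')$, so that
\begin{equation}\label{power}
\mathsf w:=\int s_\al\cdot\bar v\,dx=\partial_tz\cdot\mathsf f-a\dot a\;z'\cdot(\zeta_a*\bar\omega)(z),\qquad\frac d{dt}\frac12\|\bar v\|_{L^2}^2=\int_\T\mathsf w\,d\al .
\end{equation}

We impose two \emph{compatibility conditions}. The first is
\begin{equation}\tag{C1}\label{C1}
|\mathsf f|\le C\min(a,1),\qquad\int_\T\mathsf f\,d\al=\int_\T z\times\mathsf f\,d\al=0 .
\end{equation}
The second is that, for some $\mathsf d(t,\al)\ge0$, continuous for $t\neq t_1$ and locally bounded,
\begin{equation}\tag{C2}\label{C2}
\int_0^T\sup_\al|\mathsf w+\mathsf d|\,dt\le C .
\end{equation}

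\subsection{The Reynolds stress}
We use the following standard fact (see also \cite{IO16}). Let $\mathcal C=(-\frac14,\frac14)^3\subset B_{1/2}$.

\begin{lemma}\label{anti}
{\rm(a)} If $g\in C_c^\infty(\mathcal C)$ has zero integral, then $g=\dv Y$ with $Y\in C_c^\infty(\mathcal C)$ and $\|Y\|_{C^n}\le C_n\|g\|_{C^n}$.

{\rm(b)} If $f\in C_c^\infty(\mathcal C;\R^3)$ has zero force and torque, then $f=\dv\Sigma$ with $\Sigma\in C_c^\infty(\mathcal C)$ symmetric and $\|\Sigma\|_{C^0}\le C\|f\|_{C^1}$.

Both solutions depend linearly on the data.
\end{lemma}

\begin{proof}
Fix $\vartheta\in C_c^\infty(-\frac14,\frac14)$ of integral one, and let $A_jg=\vartheta(x_j)\int g\,dx_j$. Then
\[
g=(1-A_1)g+(1-A_2)A_1g+(1-A_3)A_2A_1g .
\]
The $j$th term has zero integral in $x_j$, and we let $Y_j$ be its primitive in $x_j$.

For (b), write $f_i=\partial_jN_{ij}$ by (a). The matrix $\int N_{ij}=-\int x_jf_i$ is symmetric. Hence the antisymmetric part of $N$ equals $\partial_lH_{ijl}$, with $H_{ijl}=-H_{jil}$. Belinfante's symmetrization $\Sigma_{ij}=\frac12(N_{ij}+N_{ji})+\partial_l(H_{ilj}+H_{jli})$ has divergence $f$.
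\end{proof}

\begin{lemma}\label{stress}
Under \eqref{C1}, there is a symmetric $\Sigma$, continuous for $t\ne t_1$, such that
\[
\dv\Sigma=\int_\T f_\al\,d\al,\qquad|\Sigma|\le C\chi_a[1].
\]
\end{lemma}

\begin{proof}
Define the shear force and the bending moment by
\[
\mathsf F(\al)=\int_0^\al\mathsf f,\qquad\mathsf M(\al)=\mathsf M_0(\al)-\int_0^\al z'\times\mathsf F .
\]
Both are periodic by \eqref{C1}, since $\int_\T z'\times\mathsf F=-\int_\T z\times\mathsf f$. By \eqref{speed}, \eqref{vbound} and \eqref{C1},
\[
|\mathsf F|+a|\mathsf F'|+a^{-1}|\mathsf M|+|\mathsf M'|\le C .
\]
The field
\[
G_\al(x)=\eta_a(y)\,\mathsf F(\al)+\tfrac12\nabla\eta_a(y)\times\mathsf M(\al)
\]
has force $\mathsf F$ and torque $z\times\mathsf F+\mathsf M$ about the origin. Thus $\partial_\al G_\al$ has force $\mathsf f$ and torque $z\times\mathsf f+\mathsf M_0'$. By \eqref{forces}, these are the force and torque of $f_\al$. So $\tilde f_\al=f_\al-\partial_\al G_\al$ has zero force and torque, and $\int_\T\tilde f_\al\,d\al=\int_\T f_\al\,d\al$ by periodicity. Moreover, $\tilde f_\al$ is supported in $\{|y|<a/4\}$ and
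\[
|\tilde f_\al|+a|\nabla\tilde f_\al|\le Ca^{-4}.
\]
Lemma~\ref{anti}(b), in the variable $y/a$, gives $\tilde f_\al=\dv\Sigma_\al$, where $\Sigma_\al$ is supported in $\{|y|<a/2\}$ and $|\Sigma_\al|\le Ca^{-3}$. Hence $|\Sigma_\al|\le C\chi_a(y)$, and we take $\Sigma=\int_\T\Sigma_\al\,d\al$.
\end{proof}

\subsection{The turbulent energy}
The function $s_\al\cdot\bar v-\mathsf w\,\beta_a(y)$ has zero integral, is supported in $\{|y|<a/4\}$ and is bounded by $Ca^{-5}$. We apply Lemma~\ref{anti}(a) to it and integrate in $\al$. Together with \eqref{mpress}, this gives a field $Y$ such that
\begin{equation}\label{en1}
\partial_t\tfrac12|\bar v|^2+\dv(\bar P\bar v-Y)=\beta_a[\mathsf w],\qquad|Y|\le Ca^{-1}\chi_a[1].
\end{equation}
Assume \eqref{C2}. Then $\mathsf r(t,\al)=\int_0^t(\mathsf w+\mathsf d)$ is continuous and bounded. For a constant $\Lambda$, to be fixed below, define
\[
k=\Lambda\chi_a[1]-\beta_a[\mathsf r],\qquad J=\int_\T\bigl(\Lambda\chi_a(y)-\mathsf r\,\beta_a(y)\bigr)b_\al\,d\al .
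\]
Every kernel satisfies $\partial_t(\psi_a(y))+\dv(\psi_a(y)b_\al)=0$. Therefore
\begin{equation}\label{en2}
\partial_tk+\dv J=-\beta_a[\mathsf w+\mathsf d].
\end{equation}

\subsection{The hull condition}
We complete the subsolution by setting
\begin{gather*}
q=\tfrac13(2k+\tr\Sigma),\qquad R=qI-\Sigma,\qquad p=\bar P-\tfrac12|\bar v|^2-q,\\
\Phi=J-Y-(k-q)\bar v-R\bar v .
\end{gather*}

\begin{proposition}\label{main}
Assume \eqref{speed}, \eqref{C1} and \eqref{C2}. Then there are infinitely many solutions with core $(z,a)$, pressure $p$ and dissipation $\mathcal D=\beta_a[\mathsf d]\ge0$. Their energy satisfies
\[
E=\tfrac12\|\bar v\|_{L^2}^2+O(1),\qquad E'=-\int_\T\mathsf d\,d\al\quad(t\neq t_1).
\]
\end{proposition}

\begin{proof}
The momentum equation in Definition~\ref{defsub} follows from \eqref{resid} and Lemma~\ref{stress}. Since $\tr R=2k$, we have
\[
e=\tfrac12|\bar v|^2+k,\qquad(e+p)\bar v+R\bar v+\Phi=\bar P\bar v+J-Y,
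\]
and the energy equation is the sum of \eqref{en1} and \eqref{en2}. Both equations hold across $t_1$, because $\bar v$ and $k$ are continuous in time.

As $\beta\le C\chi$, we can fix $\Lambda$ so large that $\frac12\Lambda\chi_a[1]\le k\le2\Lambda\chi_a[1]$ and $R\ge\frac13kI$. Then $|\Phi|\le Ck/a$ and $k\le Ca^{-2}$. Hence $R$ and $\Phi$ vanish outside the tube, $R$ is positive definite inside, and $\mathcal M\le C/a$. Theorem~\ref{hp} gives solutions satisfying \eqref{core} for almost every $t$, and thus for every $t$ by weak continuity. Their energy is
\[
E=\int e\,dx=\tfrac12\|\bar v\|_{L^2}^2+\Lambda-\int_\T\mathsf r\,d\al,
\]
and the formula for $E'$ follows from \eqref{power}.
\end{proof}

\section{Filament dynamics}\label{s5}
In this section we verify the compatibility conditions for solutions of \eqref{F}. For $|h|\le\frac12$, put
\[
d_1=\int_0^1z'(\al+rh)\,dr,\qquad d_2=\int_0^1r\,z''(\al+rh)\,dr .
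\]
Then $\Delta_hz=hd_1$ and $z'_h=d_1+hd_2$, so that
\begin{equation}\label{defK}
\frac{\Delta_hz\times z_h'}{|\Delta_hz|^3}=\frac{\mathcal K(\al,h)}{|h|},\qquad\mathcal K=\frac{d_1\times d_2}{|d_1|^3}.
\end{equation}
The function $\mathcal K$ is smooth by the chord--arc condition, and $\mathcal K(\al,0)=\frac12B[z](\al)$. We define
\begin{equation}\label{defQ}
Q[z](\al)=\int_{-1/2}^{1/2}\frac{\mathcal K(\al,h)-\mathcal K(\al,0)}{|h|}\,dh+\log\frac{|z'(\al)|}2\,B[z](\al).
\end{equation}
Let $g(r)=\int_{B_r}\eta*\eta$. This function is Lipschitz, vanishes at $0$ and equals $1$ for $r\ge\frac12$. The constant in \eqref{F} is $c_0=\int_0^1g(r)\,dr/r$.

\subsection{Asymptotics in the core}

\begin{lemma}\label{asym}
Let $z$ be a filament. As $a\to0$,
\begin{gather}
U=\frac1{4\pi}\bigl(\ell(a)B[z]+Q[z]\bigr)+O(a),\label{asU}\\
z'\cdot(\zeta_a*\bar\omega)(z)=\frac{|z'|}{4\pi a^2}+O(a^{-1}),\qquad\frac12\|\bar v\|_{L^2}^2=\frac L{4\pi}\log\frac1a+O(1),\label{asE}
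\end{gather}
where $L$ is the length of $z$. The estimates depend only on the chord--arc constant and on $\|z'\|_{C^2}$.
\end{lemma}

\begin{proof}
By Newton's theorem on radial distributions,
\[
4\pi U=\int_{-1/2}^{1/2}\frac{\mathcal K(\al,h)}{|h|}\,g\Bigl(\frac{|\Delta_hz|}a\Bigr)dh .
\]
The last factor equals $1$ unless $|h|\le Ca$. In the part of the integral containing $\mathcal K(\al,h)-\mathcal K(\al,0)$, we can thus drop it with an error $O(a)$. In the part containing $\mathcal K(\al,0)$, we replace $|\Delta_hz|$ by $|h||z'|$. This changes $g$ by $O(h^2/a)$ for $|h|\le Ca$, and the error is again $O(a)$. Since
\[
\frac12\int_{-1/2}^{1/2}g\Bigl(\frac{|h||z'|}a\Bigr)\frac{dh}{|h|}=\log\frac{|z'|}{2a}+c_0,
\]
we obtain \eqref{asU}.

Replacing $\Delta_hz$ by $hz'$, and $z_h'$ by $z'$, we get in the same way
\[
z'\cdot(\zeta_a*\bar\omega)(z)=\int(\zeta*\eta)_a(\Delta_hz)\,z'\cdot z_h'\,dh=\frac{|z'|}{a^2}\int_\R(\zeta*\eta)(0,0,r)\,dr+O(a^{-1}).
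\]
In terms of the radial Fourier transforms, the last integral is
\[
\frac1{2\pi}\int_0^\infty\hat\zeta(\rho)\hat\eta(\rho)\,\rho\,d\rho=-\frac1{2\pi}\int_0^\infty\hat\eta\,\partial_\rho\hat\eta\,d\rho=\frac1{4\pi}.
\]
Finally, $\|\bar v\|_{L^2}^2=\iint z'\cdot z_h'\;N(\Delta_hz)\,dh\,d\al$, where $N=(-\Delta)^{-1}(\eta_a*\eta_a)$. The kernel $N$ equals $1/(4\pi|x|)$ for $|x|\ge a$ and is $O(1/a)$ elsewhere. The integral in $h$ is therefore $\frac{|z'|}{2\pi}\log\frac1a+O(1)$.
\end{proof}

In particular, \eqref{asU} shows that $Q$, like $U$ and $B$, is unchanged by orientation-preserving reparametrizations.

\subsection{The compatibility conditions}

\begin{lemma}\label{balance}
For every filament, and for $V=U$, $B[z]$ or $Q[z]$,
\[
\int_\T V\times z'\,d\al=\int_\T z\times(V\times z')\,d\al=0 .
\]
\end{lemma}

\begin{proof}
The field $\bar v\times\bar\omega=\int_\T\eta_a(y)\,\bar v\times z'\,d\al$ is the divergence of the symmetric tensor $\frac12|\bar v|^2I-\bar v\otimes\bar v$, which is $O(|x|^{-6})$. Hence its force and torque vanish. For each $\al$, the integrand has force $U\times z'$, and its torque about $z(\al)$ is an exact derivative by \eqref{torque0}. This proves the claim for $U$, for every $a>0$. Letting $a\to0$ in \eqref{asU}, we obtain it first for $B$ and then for $Q$.
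\end{proof}

\begin{proposition}\label{compat}
Let $z(t)$, $0<t\le T\le1$, be uniformly chord--arc filaments, bounded in $C^3$, that solve \eqref{F} with $|\partial_tz|\le C\ell(a)$. Suppose that $a$ is sufficiently small and $0\le a\dot a\le C$. Then \eqref{speed}, \eqref{C1} and \eqref{C2} hold, with constants depending only on these bounds, and with
\[
\mathsf d=\frac{\dot a}{4\pi a}\,|z'| .
\]
\end{proposition}

\begin{proof}
The bound \eqref{speed} is immediate. By \eqref{F},
\[
\mathsf f=\Bigl(\frac1{4\pi}\bigl(\ell(a)B+Q\bigr)-U\Bigr)\times z',
\]
so \eqref{C1} follows from \eqref{asU} and Lemma~\ref{balance}. By \eqref{power} and \eqref{asE}, we have $|\mathsf w+\mathsf d|\le C(a\,\ell(a)+\dot a)$. This gives \eqref{C2}.
\end{proof}

\section{Solving the filament equation}\label{s6}
In terms of
\begin{equation}\label{slow}
\tau(t)=\frac1{4\pi}\int_0^t\ell(a),\qquad\mu(\tau(t))=\frac1{\ell(a(t))},
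\end{equation}
equation \eqref{F} becomes
\begin{equation}\label{Fmu}
\bigl(\partial_\tau z-B[z]-\mu(\tau)Q[z]\bigr)\times z'=0 .
\end{equation}
When $a(0)=0$, the function $\mu$ is merely continuous at $\tau=0$. We therefore regard it as a parameter in the Banach space $C([0,S])$.

\begin{proposition}\label{exist}
Let $\gamma$ be a smooth solution of \eqref{BF} on $[0,S]$ consisting of filaments. There is $\mu_0>0$ such that, for every $\mu\in C([0,S])$ with $\|\mu\|_\infty\le\mu_0$, equation \eqref{Fmu} has a uniformly chord--arc solution $z\in C^1([0,S];C^\infty)$ with $z(0)=\gamma(0)$. For every $n$,
\begin{equation}\label{close}
\|z-\gamma\|_{C^1([0,S];C^n)}\le C_n\|\mu\|_\infty,\qquad\|(z-\gamma)(\tau)\|_{C^n}\le C_n\Bigl(\tau^2+\int_0^\tau|\mu|\Bigr).
\end{equation}
\end{proposition}

\subsection{Functional setting}
We use the following form of the Nash--Moser theorem \cite[Part~III, Theorem~1.1.1, and Part~II, Theorem~3.1.1]{Ham82}.

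\begin{theorem}[Nash--Moser]\label{NM}
Consider a smooth tame map from an open subset of a tame Fr\'echet space into another such space. Suppose that its derivative is bijective at every point, and that the family of inverses is a continuous tame map. Then the map is locally invertible, and its local inverses are smooth tame maps.
\end{theorem}

Let
\[
\mathcal Y=C([0,S];C^\infty(\T;\R^2)),\qquad\mathcal X=\{\phi\in C^1([0,S];C^\infty(\T;\R^2)):\phi(0)=0\},
\]
graded by the norms $\|\cdot\|_n$ of $C([0,S];C^n)$ and $C^1([0,S];C^n)$ respectively. The Littlewood--Paley decomposition in $\al$ exhibits $\mathcal Y$ as a tame direct summand of the space of exponentially decreasing sequences in $C([0,S]\times\T;\R^2)$. Moreover, $\partial_\tau:\mathcal X\to\mathcal Y$ is a tame isomorphism. Thus both spaces are tame.

Choose a smooth, positively oriented orthonormal frame $\mathsf n=(\mathsf n_1,\mathsf n_2)$ of the normal planes of $\gamma$ on $[0,S]\times\T$, and write
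\[
z=\gamma+\phi\cdot\mathsf n,\qquad V=B[z]+\mu Q[z].
\]
If $\|\phi\|_1$ is small, these curves are uniformly chord--arc and $(z',\mathsf n_1,\mathsf n_2)$ is a basis. We define $\mathcal F(\phi,\mu)\in\mathcal Y$ and a scalar $\lambda$ by
\begin{equation}\label{defF}
\partial_\tau z-V=\mathcal F(\phi,\mu)\cdot\mathsf n+\lambda z' .
\end{equation}
Then \eqref{Fmu} reads $\mathcal F(\phi,\mu)=0$. Note that
\[
\mathcal F(\phi,\mu)(\tau)=\partial_\tau\phi-\mathcal N(\tau,\phi(\tau),\mu(\tau)),\qquad\mathcal N(\tau,0,0)=0 .
\]
By \eqref{defK} and \eqref{defQ}, $\mathcal N$ is a composition of smooth pointwise functions and of linear operators that lose, in total, at most three derivatives in $\al$. Hence $\mathcal F$ is a smooth tame map.

\begin{proposition}\label{inverse}
There are $n_0$ and a neighborhood of $(0,0)$ in $\mathcal X\times C([0,S])$ on which $D_\phi\mathcal F(\phi,\mu):\mathcal X\to\mathcal Y$ is bijective. The solution of $D_\phi\mathcal F(\phi,\mu)\xi=\mathsf g$ satisfies
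\[
\|\xi\|_n\le C_n\bigl(\|\mathsf g\|_{n+n_0}+\|\phi\|_{n+n_0}\|\mathsf g\|_{n_0}\bigr)\qquad\text{for all }n.
\]
\end{proposition}

We postpone the proof to Section~\ref{s8}.

\subsection{Proof of Proposition~\ref{exist}}
The derivative of $(\phi,\mu)\mapsto(\mathcal F(\phi,\mu),\mu)$ is triangular. By Proposition~\ref{inverse}, it has a tame family of inverses. This family is continuous, by the same bounds and the identity $\mathcal T_1^{-1}-\mathcal T_2^{-1}=\mathcal T_1^{-1}(\mathcal T_2-\mathcal T_1)\mathcal T_2^{-1}$. Theorem~\ref{NM} gives a smooth tame map $\mu\mapsto\phi$, defined near $0$ and vanishing at $0$, with $\mathcal F(\phi,\mu)=0$. The tame estimate for its derivative yields $\|\phi\|_n\le C_n\|\mu\|_\infty$ on a ball independent of $n$. This is the first bound in \eqref{close}.

In particular $\|\phi(\tau)\|_{C^n}\le C_n\tau$. Since $\mathcal N(\tau,0,0)=0$, the equation gives
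\[
\|\partial_\tau\phi\|_{C^n}\le C_n\bigl(\|\phi\|_{C^{n+3}}+|\mu|\bigr)\le C_n(\tau+|\mu|),
\]
and the second bound follows by integration.\qed

\section{Proof of Theorems~\ref{thm1} and~\ref{thm2}}\label{s7}
We first treat the binormal limit. For Theorem~\ref{thm1} we must also continue the curve after the core has ceased to be thin.

\subsection{Proof of Theorem~\ref{thm2}}\label{s71}
Extend $\gamma$ as a solution of \eqref{BF} to an interval $[0,S']$, $S'>S$, on which it remains embedded. In both cases, \eqref{slow} gives
\begin{equation}\label{times}
\tau(t)=\frac{t|\log\ep|}{4\pi}+O\Bigl(\frac1{|\log\ep|}\Bigr),\qquad0\le\mu\le\frac C{|\log\ep|},\qquad\text{for }0\le t\le T_\ep .
\end{equation}
In case (i) we have used that $\int_0^{T_\ep}\log(T_\ep/t)\,dt=T_\ep$, and we set $\mu(0)=0$. For small $\ep$ we have $\tau(T_\ep)\le S'$, and we extend $\mu$ continuously by a constant to $[0,S']$. Let $z$ be given by Proposition~\ref{exist}, and put $z^\ep(t)=z(\tau(t))$. Then \eqref{limit} follows from \eqref{close} and \eqref{times}.

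The curves $z^\ep$ satisfy the hypotheses of Proposition~\ref{compat} uniformly in $\ep$. Proposition~\ref{main} gives infinitely many dissipative solutions with core $(z^\ep,a)$. By \eqref{asE}, if $L(t)$ is the length of $z^\ep(t)$,
\begin{equation}\label{energy}
E(t)=\frac{L(t)}{4\pi}\log\frac1{a(t)}+O(1),\qquad E'(t)=-\frac{L(t)}{4\pi}\frac{\dot a}a .
\end{equation}

In case (ii), $\mathsf d=0$, so the solutions are conservative. By \eqref{limit}, $L(t)=L+O(1/|\log\ep|)$, which gives the value of the energy.

In case (i) it remains to check the initial datum. By \eqref{energy}, $E$ is integrable near $t=0$. By \eqref{press}, the local $L^1$ norm of $\bar P(t)$ is $O(\ell(a))$, and $\|q(t)\|_{L^1}\le C$. Thus $p$ is locally integrable up to $t=0$. As $t\to0$, $u[z^\ep(t)]\to u[\gamma(0)]$ pointwise off the curve. These fields are bounded in $L^{3/2}_{\rm loc}$, so they converge in $L^1_{\rm loc}$. Together with \eqref{Lq}, this shows that $v^\ep(t)\to u[\gamma(0)]$ in $L^1_{\rm loc}$.\qed

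\subsection{Continuation of the central curve}
For later times we let the curve move with the velocity $U$, so that $\mathsf f=0$. This is a regularized filament model of Rosenhead type \cite{Ros30}. The use of the energy to obtain global solutions of such models is due to Berselli and Gubinelli \cite{BG07}.

\begin{lemma}\label{late}
Let $a=\sqrt{\nu t}$ and $t_1>0$. For any filament $z(t_1)$, the equation $\partial_tz=U$ has a solution on $[t_1,\infty)$ consisting of uniformly chord--arc filaments. It satisfies \eqref{speed} and $|\mathsf w|\le Ct^{-3/2}$.
\end{lemma}

\begin{proof}
The velocity $U$ is given by \eqref{BS} with a smooth kernel, so it is a locally Lipschitz function of $z\in C^1(\T;\R^3)$. Hence a solution exists as long as it stays bounded in $C^1$. It is the image of $z(t_1)$ under the flow of the smooth field $\eta_a*\bar v$, and thus consists of filaments. Since $\mathsf f=0$, \eqref{power} and Plancherel's theorem give
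\[
\frac d{dt}\frac12\|\bar v\|_{L^2}^2=-\frac{a\dot a}{(2\pi)^3}\int\hat\zeta(a\xi)\,\hat\eta(a\xi)\,\bigl|\widehat{z'\delta_z}(\xi)\bigr|^2d\xi\le0 .
\]
By the Cauchy--Schwarz inequality,
\[
\|\eta_a*\bar v\|_{L^\infty}\le Ca^{-3/2},\qquad\|\nabla(\eta_a*\bar v)\|_{L^\infty}\le Ca^{-5/2}\le Ct^{-5/4}.
\]
The last function is integrable on $[t_1,\infty)$. The flow is therefore uniformly bi-Lipschitz, and the solution is global and uniformly chord--arc. The first bound gives \eqref{speed}. Finally, $|\mathsf w|\le Ca\dot a\,a^{-3}\le Ct^{-3/2}$ by \eqref{power}.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm1}}
Let $a=\sqrt{\nu t}$. Let $\gamma$ solve \eqref{BF} with $\gamma(0)=z^\circ$, on an interval $[0,S]$ where it stays embedded. By \eqref{slow},
\[
\tau(t)=\frac{t|\log t|}{8\pi}+O(t),\qquad\mu(\tau(t))\to0\qquad\text{as }t\to0 .
\]
Choose $t_1\le1$ so small that $\tau(t_1)\le S$, that $0\le\mu\le\mu_0$ on $[0,\tau(t_1)]$, and that $a(t_1)$ is as small as Proposition~\ref{compat} requires for curves obeying \eqref{close}. Extend $\mu$ by a constant to $[0,S]$. Define $z(t)$ for $t\le t_1$ by Proposition~\ref{exist} and the time change \eqref{slow}, and for $t\ge t_1$ by Lemma~\ref{late}. Set
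\[
\mathsf d=\frac{|z'|}{8\pi t}\quad\text{for }t<t_1,\qquad\mathsf d=t^{-2}\quad\text{for }t>t_1 .
\]
By Proposition~\ref{compat} and Lemma~\ref{late}, conditions \eqref{speed}, \eqref{C1} and \eqref{C2} hold on $(0,\infty)$. Proposition~\ref{main} provides the solutions, and $E'=-\int_\T\mathsf d\,d\al<0$ has the stated value for $t<t_1$. The initial datum is attained as in Section~\ref{s71}.

Since $\int_0^{\tau(t)}\mu=t/4\pi$, the second bound in \eqref{close} gives
\[
z(t)=\gamma(\tau(t))+O(t)=z^\circ+\tau(t)B[z^\circ]+O(t).
\]
This is the claimed expansion.\qed

\section{Estimates for the Biot--Savart operator}\label{s8}
This section proves Proposition~\ref{inverse}. We compute the linearizations of $B$ and $Q$, solve a model equation, and then reduce the linearized problem to that model.

We identify $\R^2$ with $\mathbb C$. For a Fourier index $j\in\mathbb Z$ we write $\langle j\rangle=(4+j^2)^{1/2}$. By $\fp\int$ we denote Hadamard's finite part over $[-\frac12,\frac12]$, namely the constant term in the expansion of $\int_{\delta<|h|<1/2}$ in powers of $\delta$ and $\log\delta$. Three types of operators on $W:\T\to\mathbb C$ will appear.
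\begin{itemize}
\item $\mathcal A$ denotes a Fourier multiplier with \emph{real} symbol of size $O(\langle j\rangle^3)$.
\item $\mathcal LW=\fp\int W(\al+h)\,dh/|h|$. This is a multiplier with symbol $O(\log\langle j\rangle)$.
\item $\mathcal R$ denotes an operator $W\mapsto\int c(\al,h)W(\al+h)\,d\mathfrak m(h)$. Here $\mathfrak m$ is Lebesgue measure on $[-\frac12,\frac12]$ plus Dirac masses at $0$ and $\pm\frac12$. The coefficient $c$ is a real $2\times2$ matrix, smooth in $\al$ uniformly in $h$.
\end{itemize}

\subsection{Structure of the linearization}
Let $z$ be a filament with $|z'|\equiv L$ and unit tangent $\mathsf t$. Fix a periodic orthonormal normal frame $(\mathsf m_1,\mathsf m_2)$, with $\mathsf m_2=\mathsf t\times\mathsf m_1$, whose twist $\theta=\mathsf m_1'\cdot\mathsf m_2$ is constant. We identify a normal field $w=W_1\mathsf m_1+W_2\mathsf m_2$ with $W=W_1+iW_2$, so that $\mathsf t\times w$ corresponds to $iW$. We write $(\cdot)^\perp$ for the orthogonal projection on the normal plane at $z(\al)$.

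\begin{lemma}\label{lin}
For normal fields $w$,
\[
(DB[z]w)^\perp=i\mathcal A_0W+\mathcal R_0W,\qquad(DQ[z]w)^\perp=i\mathcal A_1W+M(\al)\mathcal LW+\mathcal R_1W,
\]
where $M$ is a smooth real matrix. The coefficients are obtained from $z$ and the frame by finitely many derivatives, Taylor remainders in $h$, integrals and smooth pointwise functions.
\end{lemma}

\begin{proof}
Fix $\al$. Let $\mathsf e_1(h),\mathsf e_2(h)$ be the frame at $\al+h$ rotated by the angle $-\theta h$. Then $\partial_h\mathsf e_l$ is parallel to $\mathsf t_h$, and
\[
w_h=\sum_l\mathbf W_l\,\mathsf e_l,\qquad w_h'=\sum_l\partial_h\mathbf W_l\,\mathsf e_l-(\mathsf t_h'\cdot w_h)\,\mathsf t_h,\qquad\mathbf W(h):=e^{i\theta h}W(\al+h).
\]
Below, $O(h^m)$ means $h^m$ times a smooth function of $(\al,h)$, periodic in $\al$ and independent of $w$.

We have
\[
DB[z]w=L^{-3}(w'\times z''+z'\times w'')-3L^{-2}(z'\cdot w')B .
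\]
Here $z'\cdot w'=-z''\cdot w$, and $\mathsf e_l(0)\times z''$ is tangential because $z''$ is normal. Hence
\[
(DB[z]w)^\perp=iL^{-2}(\partial_\al+i\theta)^2W+O(1)W,
\]
which is the first formula.

By \eqref{defQ}, $Q=\fp\int|\Delta_hz|^{-3}\Delta_hz\times z_h'\,dh+\log|z'|\,B$. The variation of the last term has the required form, by the previous step. The variation of the integrand is
\[
\frac{(w_h-w)\times z_h'+\Delta_hz\times w_h'}{|\Delta_hz|^3}-3\,\frac{(\Delta_hz\times z_h')\;\Delta_hz\cdot(w_h-w)}{|\Delta_hz|^5}.
\]
We take the finite part of each term separately. The terms containing $w=w(\al)$ give a multiplication by a smooth matrix. For the others we use the expansions
\begin{gather*}
\Delta_hz=Lh\,\mathsf t_h-\tfrac12Lh^2\,\mathsf t_h'+O(h^3),\qquad|\Delta_hz|=L|h|\,(1+O(h^2)),\\
\mathsf t_h^\perp=O(h),\qquad\mathsf e_l(h)^\perp=\mathsf e_l(0)+O(h^2).
\end{gather*}
Since $\mathsf t_h'\times\mathsf e_l(h)$ is parallel to $\mathsf t_h$, they imply
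\begin{align*}
(w_h\times z_h')^\perp&=-iL\mathbf W+O(h^2)\mathbf W,\\
(\Delta_hz\times w_h')^\perp&=iLh\,\partial_h\mathbf W+O(h^3)\,\partial_h\mathbf W+O(h^2)\mathbf W,\\
(\Delta_hz\times z_h')\;\Delta_hz\cdot w_h&=O(h^4)\mathbf W .
\end{align*}
The normal part of the remaining terms is therefore
\[
\frac i{L^2}\fp\int\frac{h\,\partial_h\mathbf W-\mathbf W}{|h|^3}\,dh+\fp\int\frac{O(1)\mathbf W}{|h|}\,dh+\int_{-1/2}^{1/2}\operatorname{sgn}(h)\,O(1)\,\partial_h\mathbf W\,dh .
\]
The first integral is a multiplier with symbol $\fp\int|h|^{-3}(i\rho h-1)e^{i\rho h}dh$, where $\rho=2\pi j+\theta$. This symbol is real, by the symmetry $h\mapsto-h$, and it is $O(\langle j\rangle^3)$ by Taylor's formula. In the second integral we freeze the coefficient of $W(\al+h)$ at $h=0$, which gives $M\mathcal LW$ plus an operator of type $\mathcal R$. The third is of type $\mathcal R$ after integrating by parts on $[-\frac12,0]$ and $[0,\frac12]$.
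\end{proof}

\subsection{Sobolev estimates}
Consider the equation
\begin{equation}\label{model}
\partial_\tau W=i\mathcal AW+\lambda\,\partial_\al W+\mu M\mathcal LW+\mathcal RW+f,\qquad W(0)=0,
\end{equation}
on $[0,S]\times\T$. The function $\lambda$ is real, and all data are continuous in $\tau$ and smooth in $\al$. Let $N_n$ be the supremum over $\tau$ and $h$ of the $C^n_\al$ norms of $\lambda$, $M$ and $c$. We absorb the logarithmic term by letting the Sobolev index decrease in time, a device familiar from \cite{CL95}.

\begin{lemma}\label{sob}
If $N_4\le N$ and $\|\mu\|_\infty$ is small in terms of $N$ and $S$, then \eqref{model} has a unique solution $W\in C^1([0,S];C^\infty)$. For all $n\ge1$,
\[
\sup_\tau\|W\|_{H^n}\le C(n,N,S)\Bigl(\sup_\tau\|f\|_{H^{n+1}}+N_{n+3}\sup_\tau\|f\|_{H^2}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $r=1-\tau/S\in[0,1]$. Let $\|\cdot\|_{H^r}$ and $\|\cdot\|_\pm$ be the norms with Fourier weights $\langle j\rangle^r$ and $\langle j\rangle^r(\log\langle j\rangle)^{\pm1/2}$. These weights are even, and the ratio of their values at $j$ and $l$ is at most $C\langle j-l\rangle^2$. Hence multiplication by a real matrix is bounded in each of these norms by a constant times its $C^3$ norm. In particular $\|\mathcal RW\|_{H^r}\le CN\|W\|_{H^r}$, and
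\[
|\langle M\mathcal LW,W\rangle_{H^r}|\le CN\|\mathcal LW\|_-\|W\|_+\le CN\|W\|_+^2 .
\]
The inequality $|\langle j\rangle^r-\langle l\rangle^r|\,|l|\le C\langle j-l\rangle^2\langle l\rangle^r$ controls the commutator of the weight with $\lambda\partial_\al$. As $\lambda$ is real, integration by parts then gives $|\operatorname{Re}\langle\lambda\partial_\al W,W\rangle_{H^r}|\le CN\|W\|_{H^r}^2$. The operator $i\mathcal A$ is skew-adjoint on $H^r$. Altogether,
\[
\frac12\frac d{d\tau}\|W\|_{H^r}^2\le\Bigl(CN|\mu|-\frac1S\Bigr)\|W\|_+^2+CN\|W\|_{H^r}^2+\|f\|_{H^r}\|W\|_{H^r}.
\]
We require $CN\|\mu\|_\infty\le1/S$ and $\|\mu\|_\infty\le1$, and drop the first term. This already gives uniqueness.

The function $\partial_\al^nW$ solves \eqref{model} with the same operators, and with $f$ replaced by $\partial_\al^nf+f_n$. The term $f_n$ collects the derivatives that fall on $\lambda$, $M$ and $c$. By Leibniz's rule and interpolation,
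\[
\|f_n\|_{H^r}\le C_n\sum_{l=1}^nN_{l+3}\|W\|_{H^{n-l+1+r}}\le C_n\bigl(N\|W\|_{H^{n+r}}+N_{n+3}\|W\|_{H^{1+r}}\bigr).
\]
Thus the smallness condition on $\mu$ does not depend on $n$. Gronwall's lemma with $n=1$ gives $\|W\|_{H^{1+r}}\le C\sup_\tau\|f\|_{H^2}$. Applying it again for general $n$ gives the stated bound. The same estimates hold for the Fourier--Galerkin truncations of \eqref{model}, and existence follows by compactness.
\end{proof}

\subsection{Inversion of the linearized equation}

\begin{proof}[Proof of Proposition~\ref{inverse}]
Let $Z=\xi\cdot\mathsf n$ and $\mathsf g=D_\phi\mathcal F(\phi,\mu)\xi$. We differentiate \eqref{defF} and project on the normal planes of $z$:
\begin{equation}\label{lin1}
(\partial_\tau Z-DV\,Z-\lambda Z')^\perp=(\mathsf g\cdot\mathsf n)^\perp .
\end{equation}
This projection is an isomorphism on the span of $\mathsf n_1,\mathsf n_2$, so \eqref{lin1} is equivalent to the linearized equation. For the same reason, $Z=w+\varphi z'$, where $w=Z^\perp$ and $\varphi$ is a pointwise linear function of $w$. Invariance under reparametrization gives $DV(\varphi z')=\varphi V'$. Hence \eqref{lin1} becomes
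\begin{equation}\label{lin2}
(\partial_\tau w-DV\,w-\lambda w')^\perp+\varphi\,(\partial_\tau z'-V'-\lambda z'')^\perp=(\mathsf g\cdot\mathsf n)^\perp .
\end{equation}

We now pass to the normalized arclength $L^{-1}\int_0^\al|z'|$ of $z(\tau)$. In \eqref{lin2}, this only changes the real coefficient of $w'$. Next we project $\mathsf n$ on the normal planes of $z$ and orthonormalize it. If $\tilde\theta$ is the twist of this frame and $\theta$ is the mean of $\tilde\theta$, rotation by the periodic angle $\int_0^\al(\theta-\tilde\theta)$ produces a frame of constant twist $\theta$. In this frame, $(\partial_\tau w)^\perp$ and $(w')^\perp$ correspond to $\partial_\tau W$ and $\partial_\al W$, up to multiplication operators. By Lemma~\ref{lin}, equation \eqref{lin2} takes the form \eqref{model}, with $f$ the coordinate of $(\mathsf g\cdot\mathsf n)^\perp$.

The new parameter and frame are $C^1$ in $\tau$. They, and all the coefficients, are obtained from $\phi$ and $\partial_\tau\phi$ by the operations listed in Lemma~\ref{lin}, together with composition with and inversion of diffeomorphisms of $\T$. These operations are tame \cite[Part~II, Section~2]{Ham82}. So there is $n_1$ such that, for $\|\phi\|_{n_1}$ small and $\|\mu\|_\infty\le1$,
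\[
N_4\le N,\qquad N_n\le C_n(1+\|\phi\|_{n+n_1}),
\]
and the linear changes of unknown $\mathsf g\mapsto f$ and $W\mapsto\xi$ are invertible and satisfy tame estimates. For small $\|\mu\|_\infty$, Lemma~\ref{sob} gives a unique solution $\xi$. Together with the Sobolev embedding and interpolation, it also gives the required bound for $\sup_\tau\|\xi\|_{C^n}$. The bound for $\partial_\tau\xi$ follows from the equation $\partial_\tau\xi=\mathsf g+D_\phi\mathcal N\,\xi$.
\end{proof}

\appendix
\section{Proof of the $h$-principle}\label{sA}
In this appendix we prove Theorem~\ref{hp}. We follow the Baire category method of \cite{DS09,DS10}, with the energy flux included among the unknowns as in \cite{GK22,GK25}. The states are $Z=(v,\Pi,F)\in\R^3\times\mathrm{Sym}_3\times\R^3\simeq\R^{12}$. Let
\[
K_M=\{(w,\,w\otimes w,\,\tfrac12|w|^2w):|w|\le M\},
\]
and let $\mathcal U_M$ be the interior of its convex hull. A subsolution defines the state
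\[
\bar Z=(\bar v,\ \bar v\otimes\bar v+R,\ e\bar v+R\bar v+\Phi).
\]
A \emph{perturbation} is a compactly supported solution of
\begin{equation}\label{hom}
\dv v=0,\qquad\partial_tv+\dv\Pi=0,\qquad\partial_t\tfrac12\tr\Pi+\dv(F+pv)=0,
\end{equation}
where $p$ is the pressure of the subsolution.

\begin{lemma}\label{hull}
If $R$ is positive definite and $\mathcal M<M$, then $\bar Z\in\mathcal U_M$.
\end{lemma}

\begin{proof}
Use coordinates in which $R=\operatorname{diag}(r_1,r_2,r_3)$. The equation $X^2=(2\Phi_i/r_i)X+r_i$ has two roots of opposite signs, both bounded by $2|\Phi_i|/r_i+\sqrt{r_i}$. Let $X_1,X_2,X_3$ be independent random variables with mean zero, where $X_i$ takes these two values. The equation gives $\mathbb EX_i^2=r_i$ and $\mathbb EX_i^3=2\Phi_i$. Hence $\mathbb E\,X\otimes X=R$ and $\frac12\mathbb E|X|^2X=\Phi$. For $w=\bar v+X$ we obtain $|w|\le\mathcal M$ and $\mathbb E(w,w\otimes w,\frac12|w|^2w)=\bar Z$. Thus $\bar Z$ lies in the convex hull of $K_M$. It is an interior point because the hypotheses are open conditions on $\bar Z$.
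\end{proof}

\begin{lemma}\label{wave}
There is $c>0$ with the following property. Let $Z$ be continuous near a point of $\Omega$, with value $Z_*\in\mathcal U_M$ at that point. In every sufficiently small space-time ball $\mathcal B$ centered there, there are continuous perturbations $Z_N\rightharpoonup0$ such that $Z+Z_N\in\mathcal U_M$ on $\mathcal B$ and
\[
\int_{\mathcal B}|Z_N|^2\ge c\,|\mathcal B|\dist(Z_*,K_M)^2 .
\]
\end{lemma}

\begin{proof}
By Carath\'eodory's theorem, $Z_*=\sum_{i=0}^{12}\lambda_iZ^i$ is a convex combination of points of $K_M$, and we may take $\lambda_0$ to be the largest weight. Choose $i$ maximizing $\lambda_i|Z^i-Z^0|$, and set
\[
\hat Z=(\hat v,\hat\Pi,\hat F)=\tfrac12\lambda_i(Z^i-Z^0).
\]
The points $Z_*\pm2\hat Z$ lie in the convex hull, so $[Z_*-\hat Z,Z_*+\hat Z]\subset\mathcal U_M$. Also $|\hat Z|\ge\frac1{24}\dist(Z_*,K_M)$.

Let $w_0,w_i$ be the velocities of $Z^0,Z^i$. Take a unit vector $\xi\perp w_i-w_0$, and put $s=-\xi\cdot w_0$ and $\hat H=\hat F+p_*\hat v$, where $p_*$ is the pressure at the center. Then
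\begin{equation}\label{cone}
\xi\cdot\hat v=0,\qquad s\hat v+\hat\Pi\xi=0,\qquad\tfrac s2\tr\hat\Pi+\xi\cdot\hat H=0 .
\end{equation}
In the variables $(v,\Pi,H)$, with $H=F+pv$, the system \eqref{hom} has constant coefficients.

Let $\mathcal W_m$ be the class of sequences $\Delta^m\psi_N$, with $\psi_N\in C_c^\infty(\mathcal B)$ and $\|\psi_N\|_{C^n}\le C_nN^{n-2m}$ for all $n$. Fix a cutoff $0\le\vartheta\le1$ supported in $\mathcal B$ and equal to $1$ on half of its volume. We start from
\[
(\hat v,\hat\Pi,\hat H)\,\Delta^4\bigl(N^{-8}\vartheta\cos N(st+\xi\cdot x)\bigr).
\]
By \eqref{cone}, its errors in the three equations belong to $\mathcal W_4$. We remove them in turn, using
\[
\Delta\psi=\dv\nabla\psi,\qquad\Delta^2\psi=\dv\bigl(\Delta(\nabla\psi+\nabla\psi^{T})-\nabla^2\dv\psi\bigr)
\]
for scalar and vector $\psi$ respectively. A correction of $v$ in $N^{-1}\mathcal W_3$ solves the first equation and leaves an error in $\mathcal W_3$ in the second. A symmetric correction of $\Pi$ in $N^{-1}\mathcal W_1$ solves the second and leaves an error in $\mathcal W_1$ in the third. A correction of $H$ in $N^{-1}\mathcal W_0$ solves the third. Returning to $F=H-pv$, we obtain perturbations
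\[
Z_N=\bigl(\hat Z+(0,0,(p_*-p)\hat v)\bigr)\,\vartheta\cos N(st+\xi\cdot x)+O(N^{-1}).
\]
They have the required properties when $\mathcal B$ is small and $N$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hp}]
Up to a null set, $\Omega$ is a disjoint union of open cubes $\mathcal C\Subset\Omega$ on each of which $\sup\mathcal M<M:=2\inf\mathcal M$. Fix one of them. Let $X_0$ be the set of $\mathcal U_M$-valued maps on $\mathcal C$ that differ from $\bar Z$ by a continuous perturbation supported in $\mathcal C$. By Lemma~\ref{hull}, $\bar Z\in X_0$. The closure $X$ of $X_0$ in the weak topology of $L^2(\mathcal C)$ is compact and metrizable. For $Z\in X$, the difference $Z-\bar Z$, extended by zero, solves \eqref{hom}.

By Lemma~\ref{wave} and a Vitali covering argument, each $Z\in X_0$ is a weak limit of elements $\tilde Z\in X_0$ with
\begin{equation}\label{gain}
\|\tilde Z-Z\|_{L^2}^2\ge\frac c2\int_{\mathcal C}\dist(Z,K_M)^2 .
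\end{equation}
The identity from $X$ to $L^2(\mathcal C)$ with its norm topology is a pointwise limit of continuous maps, namely mollifications. By Baire's theorem, its points of continuity are dense. Let $Z$ be one of them, and let $Z_j\in X_0$ converge weakly to $Z$. Choose $\tilde Z_j$ as in \eqref{gain}, also converging weakly to $Z$. Both sequences then converge strongly, and \eqref{gain} forces $Z\in K_M$ almost everywhere. The state $\bar Z$ is a weak limit of such maps and is not one of them, so there are infinitely many.

We choose one such map in each cube and keep $\bar Z$ outside $\Omega$. As $\mathcal M$ and $p$ are locally bounded, the sum of the perturbations converges in $L^1_{\rm loc}$ and solves \eqref{hom}. The resulting velocity therefore solves \eqref{Ea}--\eqref{Ec}, and $|v|\le M\le2\mathcal M$ in each cube. Finally, the last equation in \eqref{hom} shows that every perturbation has $\int\tr\Pi\,dx=0$ for almost every $t$. This gives the statement about the energy.
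\end{proof}

\end{document}
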